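\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Uniqueness of tangent cylinders over Simons cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $C_{p,q}$ be the minimal cone over a product of spheres $\S^p\times\S^q$.
We prove, for all $p,q\ge1$, that a stationary boundary which has
$C_{p,q}\times\R$ as a multiplicity one tangent cone has no other tangent cone
at that point. Neither the hypersurface nor the cone is assumed to be minimizing
or stable.
\end{abstract}

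\section{Introduction}

By the monotonicity formula, the dilations of a minimal hypersurface about one
of its points subconverge to cones. A basic question is whether the limit
depends on the subsequence. It does not if one tangent cone has multiplicity one
and is smooth outside the origin, by the work of Allard and Almgren \cite{AlAl}
and Simon \cite{Si83}. When the singular set of the cone is larger, the question
is open in general.

The first cones to consider are then the cylinders over the Simons cones
$$
C_{p,q}=\{(x,y)\in\R^{p+1}\times\R^{q+1}\ :\ q|x|^2=p|y|^2\},\qquad p,q\ge1 .
$$
Simon \cite{Si94} proved the uniqueness of the tangent cone $C_{p,q}\times\R$
for $p+q\ge7$. For area-minimizing hypersurfaces, Sz\'ekelyhidi \cite{Sze}
proved it for $C_{3,3}\times\R$, and Firester, Tsiamis and Wang \cite{FTW} for
$C_{2,4}\times\R$. These are exactly the cases where $C_{p,q}$ is
area-minimizing, so that the Hardt--Simon foliation \cite{HaSi} provides
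barriers near the singular line.

Seven cones remain: the six unstable ones, with $p+q\le5$, and $C_{1,5}$. They
have no such foliation, and to our knowledge uniqueness was not known for any of
them. The first one gives the cylinder $C_{1,1}\times\R\subset\R^5$ over the
Clifford cone. This cylinder is not even isolated among minimal cones, since it
is a limit of cones over the minimal hyperspheres of Hsiang \cite{Hsi}.

We work with \emph{minimal boundaries}, that is, boundaries of open sets which
are stationary as multiplicity one varifolds. They may have any kind of
singularity compatible with this definition, and no stability is assumed. Our
main result is the following.

\begin{thm}\label{th:main}
Let $p,q\ge1$ and let $\Sigma$ be a minimal boundary in an open subset of
$\R^{p+q+3}$. If $C_{p,q}\times\R$, with multiplicity one, is a tangent cone of
$\Sigma$ at some point, then it is the only tangent cone at this point. The same
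holds for the tangent cones at infinity of a minimal boundary of $\R^{p+q+3}$.
\end{thm}

Besides the seven cones above, this also removes the minimizing hypothesis for
$C_{3,3}$ and $C_{2,4}$. In $\R^5$, the theorem of Marques and Neves \cite{MaNe}
turns it into a statement about densities.

\begin{cor}\label{cor}
There is $\delta>0$ such that a minimal boundary in an open subset of $\R^5$ has
a unique tangent cone at each point of density less than $\frac\pi2+\delta$.
\end{cor}

Theorem~\ref{th:main} comes from a symmetry result. For $k\ge1$ we write
$\bC=C_{p,q}\times\R^k$ and $G=O(p+1)\times O(q+1)$. By a rotation we mean any
linear isometry.

\begin{thm}\label{th:sym}
Let $p,q,k\ge1$.
\begin{enumerate}
\item Let $K$ be a cone which is a minimal boundary and is close enough to $\bC$
as a varifold. Then a rotation of $K$ is invariant by $G$. If $k=1$, either $K$
is a rotation of $\bC$ or $K$ is smooth outside the origin.
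\item Let $\Sigma$ be a minimal boundary of $\R^{p+q+2+k}$ which has $\bC$, with
multiplicity one, as a tangent cone at infinity. If $k\ge2$, assume that all its
tangent cones at infinity are rotations of $\bC$. Then a translate of $\Sigma$
is invariant by $G$.
\end{enumerate}
\end{thm}

In particular, an embedded minimal hypersurface of $\S^{p+q+2}$ close to the
suspension of $\S^p\times\S^q$ has cohomogeneity one, as in Hsiang's
construction. For $k\ge2$ our uniqueness result is only conditional: we prove
that the cylinder cannot rotate (Proposition~\ref{prop:norot}), but not that it
cannot deform into another invariant cone.

For $k=0$, the second item is due to Simon and Solomon \cite{SiSo} when the cone
is minimizing (see also \cite{EdSp}) and to Mazet \cite{Maz} in general. We
follow the scheme of \cite{Maz}. There, the spectrum of the Jacobi operator gives
precise asymptotics, Alexandrov reflection gives the symmetry (as in
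\cite{Sch}), and an ordinary differential equation finishes the proof. Its key
feature is that the unstable Jacobi fields are all $G$-invariant, so they do not
obstruct the reflection.

For a cylinder, $\Sigma$ is not a graph near the axis at any scale, so there is
no asymptotic expansion from which to start the reflection. We therefore never
estimate the distance from $\Sigma$ to $\bC$. We estimate only the distance from
$\Sigma$ to its own mirror image. A quantitative form of Alexandrov reflection
shows that this distance cannot concentrate near the axis, and the spectrum then
shows that it decays. Hence the mirrors converge, and they determine the cone.

Several other ideas are borrowed. The form of the non-concentration estimate is
that of Sz\'ekelyhidi \cite{Sze}. Improving an approximate symmetry from scale to
scale is an idea of Brendle and Choi \cite{BrCh}. The midpoints of chords play the
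role of the Alexandrov function of \cite{KKS}. At singular contact points we use
the Hopf lemma of \cite{CHHW,HHW}, and positive Jacobi fields on tangent cones as
in Simon's maximum principle \cite{Si87}.

Section~\ref{sec:prel} collects facts on minimal boundaries and on the Jacobi
fields of $\bC$. Section~\ref{sec:alex} contains the reflection argument, which
is the main step. In Section~\ref{sec:sym} we prove the decay of the asymmetry.
In Section~\ref{sec:ode} we study the invariant cones and prove the results
stated above. An appendix gives a lemma on positive Jacobi fields.

\section{Preliminary results}\label{sec:prel}

We fix $p,q,k\ge1$ and set $d=p+q$ and $n=d+1+k$. Points of $\R^{n+1}$ are written
$X=(x,y,z)\in\R^{p+1}\times\R^{q+1}\times\R^k$, and $r=|(x,y)|$ is the distance
to the axis of $\bC$. We also write $X=(t,w)$ with $t=x_1$ and $w\in\R^n$. The
direction $e_1$ is called vertical, and $\sigma(t,w)=(-t,w)$.

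\subsection{Minimal boundaries}

A minimal boundary in an open set $U$ is a set $\Sigma=U\cap\partial\Omega$,
where $\Omega\subset U$ is open and has locally finite perimeter, $\Sigma$ is the
support of the perimeter measure, and the multiplicity one varifold of the
reduced boundary is stationary in $U$. We may always replace $\Omega$ by
$U\setminus\overline\Omega$.

The density $\Theta$ of $\bC$ is less than $2$ (see \cite{Maz}). We fix
$\Lambda\in(\Theta,2)$. Let $\cM(U)$ be the set of minimal boundaries in $U$ such
that $\mathcal H^n(\Sigma\cap B)\le\Lambda\omega_n\rho^n$ for each ball
$B\subset U$ of radius $\rho$, and let $\cM=\cM(\R^{n+1})$. By monotonicity, a
minimal boundary belongs to $\cM(U)$ for a small ball $U$ about any point of
density less than $\Lambda$. An entire one belongs to $\cM$ if its density at
infinity is less than $\Lambda$. We use the following standard consequences of
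$\Lambda<2$ and of Allard's theorems \cite{All}.

\begin{itemize}
\item[(a)] If $U_j$ exhausts $U$, a sequence $\Sigma_j\in\cM(U_j)$ subconverges
to some $\Sigma\in\cM(U)$, as varifolds and locally in Hausdorff distance. The
sets $\Omega_j$ converge in $L^1_{loc}$, and the convergence is smooth near the
regular part $\reg\Sigma$.
\item[(b)] A cone of $\cM$ invariant by $n-2$ independent translations is a
hyperplane. Indeed, a union of half-hyperplanes which bounds a set has an even
number of sheets, so the corresponding geodesic net of $\S^2$ has no vertex. By
dimension reduction, singular sets have dimension at most $n-3$.
\item[(c)] If $\Sigma\in\cM$, then $\reg\Sigma$ is connected, since by (b) each
component is stationary and so has density at least $1$ at infinity. By
analyticity and (b), two elements of $\cM$ which share an open piece are equal.
If $\Sigma$ is symmetric with respect to a hyperplane $H\ne\Sigma$, then
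$\reg\Sigma$ is transverse to $H$, and its part on each side of $H$ is connected.
\item[(d)] Let $R_\Sigma(X)$ be the supremum of the radii $\rho$ such that
$B(X,\rho)\subset U$ and $\Sigma\cap B(X,\rho)$ is regular with $|A|\le1/\rho$.
If $\Sigma_j\to\Sigma\in\cM$ and $X_j\to X$, then
$R_{\Sigma_j}(X_j)\to R_\Sigma(X)$.
\end{itemize}

Non flat cones of $\cM$ form a compact set, and each of them has regular points
in $\{t>0\}$. So we can fix $\tau>0$ such that each non flat cone $K\in\cM$
contains a point $X$ with
\begin{equation}\label{eq:tau}
|X|=1,\qquad R_K(X)>\tau,\qquad t(X)>\tau .
\end{equation}

Suppose that two sequences $\Sigma_j$ and $\Sigma_j'$ converge to the same
$\Sigma$. Over compact subsets of $\reg\Sigma$, they are graphs of functions
$u_j$ and $u_j'$ along the normal $\nu$ pointing out of $\Omega$. We call
$f_j=u_j'-u_j$ the \emph{gap} from $\Sigma_j$ to $\Sigma_j'$. Up to a factor
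$1+o(1)$, $|f_j|$ is the distance from $\Sigma_j$ to $\Sigma_j'$. The gap solves
a linear elliptic equation whose coefficients converge smoothly to those of the
Jacobi operator $\Delta+|A|^2$.

We shall use two theorems. The first is due to Simon \cite{Si83,Si85}.

\begin{thm}\label{th:simon}
If a stationary integral varifold has a multiplicity one tangent cone, at a point
or at infinity, which is smooth outside the origin, then this tangent cone is
unique.
\end{thm}

The second is the Hopf lemma without smoothness assumption of \cite{HHW}, which
is also the static case of the one in \cite{CHHW}. It is proved there for tame
points, that is, points whose tangent cones are smooth with multiplicity one
outside an $\mathcal H^{n-1}$-null set. By (a) and (b), all our points are tame.

\begin{thm}\label{th:hopf}
Let $\Sigma,\Sigma'\in\cM$ and $P\in\Sigma\cap\Sigma'$. Let $\mathbb H$ be an open
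half-space with $P\in\partial\mathbb H$, such that $\partial\mathbb H$ is not a
tangent cone of $\Sigma$ or of $\Sigma'$ at $P$. If $\reg\Sigma\cap\mathbb H$ and
$\reg\Sigma'\cap\mathbb H$ are disjoint near $P$, then $P$ is a regular point of
both hypersurfaces and their tangent planes at $P$ are distinct.
\end{thm}

\subsection{The Simons cylinders and their mirrors}

The cylinder $\bC$ bounds $\Omega_\bC=\{q|x|^2<p|y|^2\}$, and its outer normal is
$\nu=(qx,-py,0)/(\sqrt{pq}\,r)$. On $\overline\Omega_\bC$ we have
$|t|\le\kappa|w|$, where $\kappa=\sqrt{p/q}$. We measure closeness to $\bC$ by
$$
D(\rho)=\rho^{-n-1}\,\big|(\Omega\,\triangle\,\Omega_\bC)\cap B_\rho\big| .
$$
If $\Sigma_j\in\cM(B_{R_j})$ with $R_j\to\infty$, and $D(1)\to0$ along the
sequence, then $\Sigma_j\to\bC$ in all of $\R^{n+1}$, by (a) and (c).

For an affine function $\ell$ of $(y,z)$, let $\sigma_\ell$ be the reflection in
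the hyperplane $H_\ell=\{t=\ell(y,z)\}$. We set
$\|\ell\|_\rho=|\ell(0)|/\rho+|\nabla\ell|$. To first order,
$\sigma_\ell\sigma X=X+2(\ell e_1-t\nabla\ell)$. If
$\ell=\lambda+\langle\xi,y\rangle+\langle\zeta,z\rangle$, the normal component of
this Killing field on $\bC$ is
\begin{equation}\label{eq:J}
J_\ell=\frac{2x_1}{\sqrt{pq}\,r}
\big(q\lambda+d\langle\xi,y\rangle+q\langle\zeta,z\rangle\big).
\end{equation}
Let $\Sigma_j\to\bC$, $\ell_j\to0$ and $\ell_j'=\ell_j+\lambda_j(\ell+o(1))$ with
$\lambda_j\to0$. The gaps $f_j$ and $f_j'$ from $\Sigma_j$ to
$\sigma_{\ell_j}\Sigma_j$ and to $\sigma_{\ell_j'}\Sigma_j$ then satisfy
\begin{equation}\label{eq:change}
f_j'-f_j=\lambda_j(J_\ell+o(1))\quad\text{on compact subsets of }\reg\bC .
\end{equation}

\subsection{The kernel of the linearized operator}

Let $\Phi$ and $\Psi$ be spherical harmonics of degrees $i$ and $j$ on $\S^p$ and
$\S^q$. The function $F(r,z)\Phi\Psi$ is a Jacobi field on $\bC$ if and only if
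\begin{equation}\label{eq:F}
F_{rr}+\frac drF_r-\frac{\mu_{ij}-d}{r^2}F+\Delta_zF=0,\qquad
\mu_{ij}=\frac dp\,i(i+p-1)+\frac dq\,j(j+q-1).
\end{equation}
For $i+j\ge1$, let $\gamma_{ij}\ge0$ be defined by
$\gamma_{ij}(\gamma_{ij}+d-1)=\mu_{ij}-d$. Then $\gamma_{10}=\gamma_{01}=0$,
$\gamma_{11}=1$, and all the other exponents are larger than $1$. We fix
$\alpha\in(0,1)$ such that no exponent lies in $(1,1+\alpha]$. The mode $i=j=0$,
which carries the instability, will never appear.

\begin{lem}\label{lem:kernel}
Let $f$ be a Jacobi field on $\reg\bC$ such that $f\circ\sigma=-f$ and
$|f|\le C(1+|X|)^{1+\alpha}$. Then $f=J_\ell$ for some $\ell$.
\end{lem}

\begin{proof}
Since $f$ is odd, only harmonics $\Phi$ which are odd in $x_1$ appear in its
expansion, so $i\ge1$. Let $F$ be the coefficient of $\Phi\Psi$ and
$\gamma=\gamma_{ij}$. By \eqref{eq:F}, $h=r^{-\gamma}F$ solves
$$
r^{-d-2\gamma}\partial_r\big(r^{d+2\gamma}\partial_rh\big)+\Delta_zh=0 .
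$$
Moreover $r^{d+2\gamma-2}h^2=r^{d-2}F^2$ is locally integrable up to $r=0$. By a
result of Simon \cite{Si21} (see \cite[Section 2]{EdSz}), such a solution is a
sum of homogeneous polynomial solutions in $r^2$ and $z$, and those of different
degrees are orthogonal on half-spheres for the weight $r^{d+2\gamma}$. By the
growth bound, a polynomial of degree $m$ occurs only if $\gamma+m\le1+\alpha$. So
either $(i,j)=(1,0)$ and $h$ is an affine function of $z$, or $(i,j)=(1,1)$ and
$h$ is constant. These are the functions \eqref{eq:J}.
\end{proof}

\section{Alexandrov reflection}\label{sec:alex}

\subsection{An estimate at contact points}

We say that $P=(s,0)$, with $s\ge0$, is a \emph{contact point} of $\Sigma$ if
\begin{itemize}
\item both $(s,0)$ and $(-s,0)$ belong to $\Sigma$, and
\item if $s=0$ and $P$ is regular, the tangent plane at $P$ contains $e_1$.
\end{itemize}
By (a), a limit of contact points is a contact point of the limit hypersurface.
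To $P$ we associate the open subset of $\Sigma$
$$
\Gamma(\Sigma,P)=\big\{X\in\Sigma\setminus\{P\}\ :\
R_\Sigma(X)>\tau|X-P|,\ \ t(X)>\tau|X-P|\big\}.
$$
In Alexandrov's method, a contact forces symmetry. The next lemma says that if
the reflection works up to an error $\eps$, then a contact forces symmetry up to
an error $C_0\eps$. The constant does not depend on the curvature of $\Sigma$
near $P$.

\begin{lem}\label{lem:contact}
There is $C_0\ge2$ with the following property. Let $\Sigma\in\cM(B_1)$ and
$\eps>0$ be such that
\begin{equation}\label{eq:refl}
(t,w)\in\Omega\ \text{ and }\ t>\eps|w|\quad\Longrightarrow\quad
(2\eps|w|-t,w)\in\Omega .
\end{equation}
Let $P=(s,0)$ be a contact point with $s\le1/C_0$. Then
$$
\dist(X,\sigma\Sigma)\le C_0\,\eps\,|X-P|\qquad
\text{for all }X\in\Gamma(\Sigma,P)\cap B(P,1/C_0).
$$
\end{lem}

\begin{proof}
Assume that $\Sigma_j,\eps_j,P_j$ contradict the statement for $C_0=j$. Let $Q_j$
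be the supremum of $\dist(X,\sigma\Sigma_j)/|X-P_j|$ over
$\Gamma(\Sigma_j,P_j)\cap B(P_j,1/j)$. Since $P_j\in\sigma\Sigma_j$, we have
$j\eps_j<Q_j\le1$. Let $X_j$ be a point where the quotient is at least $Q_j/2$.
We dilate about the origin so that $|X_j-P_j|=1$. This preserves \eqref{eq:refl}
and $Q_j$, and we keep the same notation, with $P_j=(s_j,0)$.

Along a subsequence, $s_j\to s\in[0,\infty]$. Moreover $\Sigma_j$ and
$\sigma\Sigma_j$ converge to elements $\Sigma$ and $\Sigma'$ of $\cM$, and
$P_j\to P\in\Sigma\cap\Sigma'$. If $s=\infty$, these limits are taken after a
translation by $-P_j$, and we agree that $t=+\infty$ on the limit. Let
$U=\{t>0\}$, which is the whole space if $s=\infty$. If $s<\infty$, then
$\Sigma'=\sigma\Sigma$ and $P$ is a contact point. By (d), $X_j$ converges to a
point $X_\infty\in\reg\Sigma\cap U$.

By \eqref{eq:refl}, each point $(t,w)\in\overline\Omega_j$ with $t>\eps_j|w|$
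satisfies
\begin{equation}\label{eq:shift}
(t-2\eps_j|w|,w)\in\sigma\overline\Omega_j .
\end{equation}
So the limit domains satisfy $\Omega\cap U\subset\Omega'$.

\medskip\noindent\emph{Step 1: $\Sigma'=\Sigma$.}
Otherwise, by the inclusion, the maximum principle and (c), the regular parts of
$\Sigma$ and $\Sigma'$ are disjoint in $U$. If $s>0$, Theorem~\ref{th:hopf},
applied with a generic half-space, shows that $P\in U$ is a common regular point,
which is absurd. If $s=0$, the hyperplane $\partial U$ is not a tangent cone at
$P$: otherwise $P$ would be a regular contact point with horizontal tangent
plane. So Theorem~\ref{th:hopf} applies with $\mathbb H=U$. It says that $P$ is
regular and that $T_P\Sigma\neq\sigma(T_P\Sigma)$. But $T_P\Sigma$ contains $e_1$,
a contradiction.

\medskip\noindent\emph{Step 2: a positive Jacobi field.}
By Step 1, $\Omega'=\Omega$ and $Q_j\to0$. By (c), $\reg\Sigma\cap U$ is
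connected. Let $f_j$ be the gap from $\Sigma_j$ to $\sigma\Sigma_j$. By
\eqref{eq:shift}, $f_j\ge-C\eps_j$ on each compact subset of $\reg\Sigma\cap U$.
We have $\eps_j=o(Q_j)$, and $|f_j|$ is comparable to $Q_j$ at $X_j$. By Harnack's
inequality, a subsequence of $f_j/Q_j$ converges to a positive Jacobi field $f$
on $\reg\Sigma\cap U$. The definition of $Q_j$ and (d) give
\begin{equation}\label{eq:lin}
f(X)\le|X-P|\qquad\text{on }\Gamma(\Sigma,P)\cap B(P,1).
\end{equation}

\medskip\noindent\emph{Step 3: $P$ is not regular.}
Assume that it is. If $s>0$, then $f(P)=0$ because
$P_j\in\Sigma_j\cap\sigma\Sigma_j$. This is impossible, so $s=0$ and $T_P\Sigma$
contains $e_1$. Choose orthonormal coordinates $w=(\xi,\eta)$ in which
$\Omega_j=\{\eta<v_j(t,\xi)\}$ near the origin, with $v_j$ converging smoothly.
The function
$$
g_j(t,\xi)=v_j(-t,\xi)-v_j(t,\xi)
$$
solves a uniformly elliptic linear equation with uniformly smooth coefficients
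and no zeroth order term. It vanishes on $\{t=0\}$.

On a fixed half-ball $B^+\subset\{t>0\}$ we have $g_j\ge-C\eps_j$. This follows
from \eqref{eq:shift} where $t>\eps_j|w|$, and from $|g_j|\le Ct$ elsewhere. By
Step 2, $g_j\ge cQ_j$ on a fixed ball inside $B^+$. Let $h_j$ solve the same
equation in $B^+$, with boundary values $0$ on the flat part and $1$ on the curved
part. Then $h_j\le Ct$ near the origin, and $g_j+C\eps_jh_j$ is a non negative
solution. Harnack's inequality and Hopf's barrier, applied to this solution, give
$$
g_j(t,0)\ge(c'Q_j-C'\eps_j)\,t\qquad\text{for }0\le t\le t_0,
$$
with $c',C',t_0$ independent of $j$. But since $P_j$ is a contact point, either
$s_j>0$ and $g_j(s_j,0)=0$, or $s_j=0$ and $\partial_tg_j(0,0)=0$. Both are
impossible for large $j$.

\medskip\noindent\emph{Step 4: $P$ is not singular.}
Assume that it is. The tangent cones at $P$ are not flat, so by \eqref{eq:tau} and
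(d) the set $\Gamma(\Sigma,P)$ accumulates at $P$. Let $m_i$ be the supremum of
$f(X)/|X-P|$ over $\Gamma(\Sigma,P)\cap B(P,1/i)$. By \eqref{eq:lin},
$0<m_i\le1$. Let $Y_i$ be a point where this quotient is at least $m_i/2$.

We dilate $\Sigma$ about $P$ by the factor $1/|Y_i-P|$ and we divide $f$ by
$f(Y_i)$. A subsequence converges to a non flat cone $K$, whose vertex we take as
the origin. Let $K^*$ be $\reg K$ if $s>0$, and $\reg K\cap\{t>0\}$ if $s=0$. In
the second case $K$ is symmetric, so $K^*$ is connected in both cases. The points
$Y_i$ converge to a point of $K^*$. By Harnack's inequality we obtain a positive
Jacobi field $\hat f$ on $K^*$.

Let $X$ be a point of $K$ satisfying \eqref{eq:tau}. For $\rho<1$, the point
$\rho X$ is a limit of rescaled points of $\Gamma(\Sigma,P)\cap B(P,1/i)$. Hence
$\hat f(\rho X)\le2\rho$. Harnack's inequality on $K^*$ is invariant by
dilations. So for each compact set $W\subset K^*$ there is $C$ such that
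$\hat f\le C\rho$ on $\rho W$ for all $\rho<1$. This contradicts
Lemma~\ref{lem:cone} in the appendix.
\end{proof}

\subsection{Non-concentration of the asymmetry}

We measure the asymmetry of $\Sigma$ with respect to $H_\ell$ in two ways. The
first only sees the part of $\Sigma$ far from the axis:
$$
b(\ell,\rho)=\sup\big\{\dist(X,\sigma_\ell\Sigma)\ :\
X\in\Sigma,\ |X|\le\rho,\ r\ge\rho/4\big\}.
$$
For the second, let $Z(\ell,\rho)$ be the set of points at distance at most
$(\kappa+1)\rho$ from $H_\ell$ whose projection on $H_\ell$ is within $\rho$ of
that of the origin. A \emph{chord} is an open segment orthogonal to $H_\ell$,
contained in $\Omega$, with both ends on $\Sigma$. We set
$$
a(\ell,\rho)=\sup\big\{\dist(M,H_\ell)\ :\
M\text{ is the midpoint of a chord contained in }Z(\ell,\rho)\big\}.
$$
Thus $a(\ell,\rho)\le(\kappa+1)\rho$, and $a$ is non decreasing in $\rho$.

Let $\Sigma_j\to\bC$ and $\ell_j\to0$. For large $j$, the top and the bottom of
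$Z(\ell_j,\rho)$ do not meet $\overline\Omega_j$, so each point of
$\Omega_j\cap Z(\ell_j,\rho)$ lies on a chord contained in $Z(\ell_j,\rho)$. Away
from the axis, a dense set of points of $\Sigma_j$ are ends of chords. The mirror
image of one end of a chord is at distance at most $2a$ from the other end. So
the gap from $\Sigma_j$ to $\sigma_{\ell_j}\Sigma_j$ satisfies
\begin{equation}\label{eq:gap}
|f_j|\le3\,a(\ell_j,\rho)\quad\text{on compact subsets of }
\reg\bC\cap\{|w|<\rho\},\text{ for large }j .
\end{equation}
Conversely, we have the following estimate.

\begin{prop}\label{prop:nonconc}
There are $\eps_1,C_1>0$ such that, if $\Sigma\in\cM(B_{\rho/\eps_1})$,
$D(\rho)\le\eps_1$ and $\|\ell\|_\rho\le\eps_1$, then
$$
a(\ell,\rho)\le\tfrac18\,a(\ell,2\rho)+C_1\,b(\ell,\rho).
$$
\end{prop}

\begin{proof}
We may take $\rho=1$. If the statement is false, there are $\Sigma_j\to\bC$ and
$\ell_j\to0$ such that, with $a_j=a(\ell_j,2)>0$,
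$$
a(\ell_j,1)>a_j/8\qquad\text{and}\qquad b(\ell_j,1)=o(a_j).
$$
After rigid motions tending to the identity, the mirror is $\{t=0\}$ and the
chords are vertical. By \eqref{eq:gap}, $f_j/a_j$ subconverges to a Jacobi field
on the connected set $\reg\bC\cap\{|w|<2\}$. This field vanishes on an open set,
hence everywhere. So
\begin{equation}\label{eq:small}
f_j=o(a_j)\quad\text{in }C^1_{loc}(\reg\bC\cap\{|w|<2\}).
\end{equation}
For a chord, we denote its midpoint by $(m,w)$.

\medskip\noindent\emph{Chords away from the axis.}
We claim that $m=o(a_j)$ for any sequence of chords of $\Sigma_j$ whose ends
converge to regular points of $\bC\cap\{|w|<2\}$. If one of the limit points has
$t\ne0$, then $\Sigma_j$ is a graph with bounded slope over $\{t=0\}$ near it. The
two limit points are then distinct and symmetric, and the claim follows from
\eqref{eq:small}.

Otherwise both ends converge to a regular point of $\bC\cap\{t=0\}$. There $e_1$
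is a principal direction with non zero curvature. So $\Sigma_j$ is locally a graph
$\eta=v_j(t,\xi)$ with $|\partial_t^2v_j|\ge c>0$. We freeze $\xi$ at its value on
the chord. The function $v_j(2m-t)-v_j(t)$ vanishes at both ends, so there is
$t_*$ with $v_j'(2m-t_*)=-v_j'(t_*)$. With $g_j(t)=v_j(-t)-v_j(t)$, we get
$$
|g_j'(t_*)|=|v_j'(2m-t_*)-v_j'(-t_*)|\ge2c|m| .
$$
By \eqref{eq:small} and elliptic estimates, $g_j'=o(a_j)$. The claim is proved.

\medskip\noindent\emph{A contact point on the axis.}
Replacing $\Sigma_j$ by $\sigma\Sigma_j$ if necessary, there is a chord with
midpoint $(m,\bar w_j)$ such that $m>a_j/8$ and $|\bar w_j|\le1$. We maximize
$$
m-4a_j|w-\bar w_j|
$$
over the chords contained in $Z(0,2)$. The supremum is larger than $a_j/8$, and
$m\le a_j$. So along a maximizing sequence, the midpoints subconverge to a point
$(m_j,w_j)$ with $m_j\ge a_j/8$ and $|w_j|\le5/4$, and the ends subconverge to
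points $(m_j\pm s_j,w_j)$ of $\Sigma_j$. By the triangle inequality, all chords in
$Z(0,2)$ satisfy
$$
m\le m_j+4a_j|w-w_j| .
$$
If a point of a chord is above a height $\psi\ge m$, its reflection in the height
$\psi$ is still in the chord. Hence, when $(m_j,w_j)$ is taken as the origin,
\eqref{eq:refl} holds in $B_{1/2}$ with $\eps=4a_j$. In these coordinates
$P_j=(m_j+s_j,w_j)$ is a contact point. Indeed, if $s_j=0$ and $P_j$ is regular,
the tangent plane contains the limit direction $e_1$ of the chords.

Since $m_j\ge a_j/8$, the claim shows that $P_j$ subconverges to a point $P$ of the
axis. Then $s_j$, $m_j$ and $a_j$ tend to $0$. Fix $\delta<1/(2C_0)$. As
$\bC-P=\bC$, \eqref{eq:tau} gives $Y\in\bC$ with $|Y-P|=\delta$,
$R_\bC(Y)>\tau\delta$ and $t(Y)>\tau\delta$. At this point
$\langle\nu,e_1\rangle\ge\tau/\kappa$. Let $Y_j\in\Sigma_j$ converge to $Y$. The
image of $\Sigma_j$ by the reflection in $\{t=m_j\}$ is
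$\sigma\Sigma_j+2m_je_1$. By \eqref{eq:small}, its distance to $Y_j$ is
$$
2m_j\big(\langle\nu(Y),e_1\rangle+o(1)\big)
\ \ge\ \Big(\frac{\tau}{4\kappa}+o(1)\Big)a_j .
$$
By Lemma~\ref{lem:contact}, applied in the ball of radius $1/2$, this distance is
at most $4C_0(\delta+o(1))a_j$. For small $\delta$ this is a contradiction.
\end{proof}

\section{Symmetries of minimal boundaries close to a cylinder}\label{sec:sym}

\subsection{Decay of the asymmetry}

We first compare two mirrors.

\begin{lem}\label{lem:mirrors}
After decreasing $\eps_1$ and increasing $C_1$, the following holds. If
$\Sigma\in\cM(B_{\rho/\eps_1})$, $D(\rho)\le\eps_1$ and
$\|\ell\|_\rho,\|\ell'\|_\rho\le\eps_1$, then
\begin{align}
|b(\ell,\rho)-b(\ell',\rho)|&\le C_1\,\rho\,\|\ell-\ell'\|_\rho,\label{eq:S1}\\
\rho\,\|\ell-\ell'\|_\rho&\le C_1\big(b(\ell,\rho)+b(\ell',2\rho)\big).\label{eq:S2}
\end{align}
\end{lem}

\begin{proof}
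The first inequality follows from
$\dist(X,\sigma_\ell\Sigma)=\dist(\sigma_\ell X,\Sigma)$. If the second is false,
take $\rho=1$ and a sequence of counterexamples with $\Sigma_j\to\bC$ and
$\ell_j,\ell_j'\to0$. We may assume that
$(\ell_j'-\ell_j)/\|\ell_j'-\ell_j\|_1$ converges to some $\ell\neq0$. By
\eqref{eq:change}, $J_\ell$ vanishes on $\bC\cap\{r>1/2,\ |X|<1\}$. This
contradicts \eqref{eq:J}.
\end{proof}

We now show that, as long as $\Sigma$ stays close to $\bC$, its asymmetry decays
faster than linearly. We write $\rho_i=2^{-i}$.

\begin{prop}\label{prop:decay}
There is $C_2$ such that, for each $\eta>0$, the following holds for $\eps$ small
enough. Let $I\in\mathbb N$ and $\Sigma\in\cM(B_{1/\eps})$ be such that
$D(\rho_i)\le\eps$ for $0\le i\le I$. Then there is $\ell$ with
$$
\|\ell\|_{\rho_I}\le\eta\qquad\text{and}\qquad
b(\ell,\rho_i)\le C_2\,\rho_i^{1+\alpha}\quad\text{for }0\le i\le I .
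$$
\end{prop}

\begin{proof}
For $0\le i\le I$, let $\ell_i$ minimize $b(\cdot,\rho_i)$ on
$\{\|\ell\|_{\rho_i}\le\eps_1/2\}$, and let $\beta_i=b(\ell_i,\rho_i)/\rho_i$. As
$\eps\to0$, the quantities $b(0,\rho_i)/\rho_i$ and $b(0,2\rho_i)/\rho_i$ tend to
$0$, uniformly in $i$ and $\Sigma$. So do $\beta_i$ and, by \eqref{eq:S2},
$\|\ell_i\|_{\rho_i}$.

Assume that, for some $i\le I$ and $N\ge1$,
\begin{equation}\label{eq:ind}
\beta_h\le N\rho_h^\alpha\qquad\text{for }0\le h\le i .
\end{equation}
By \eqref{eq:S2}, $\|\ell_h-\ell_{h-1}\|_{\rho_h}\le CN\rho_h^\alpha$ for
$1\le h\le i$. The norm $\|\cdot\|_\rho$ is non increasing in $\rho$, so by
summing we get $\|\ell_i-\ell_h\|_{\rho_h}\le CN\rho_h^\alpha$. Then
\eqref{eq:S1} gives
\begin{equation}\label{eq:b}
b(\ell_i,\rho_h)\le C_2N\rho_h^{1+\alpha}\qquad\text{for }0\le h\le i .
\end{equation}
We now iterate Proposition~\ref{prop:nonconc} with the fixed mirror $H_{\ell_i}$,
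starting from $a(\ell_i,2)\le2(\kappa+1)$. Since $2^{1+\alpha}/8\le1/2$, we obtain
\begin{equation}\label{eq:a}
a(\ell_i,\rho_h)\le CN\rho_h^{1+\alpha}\qquad\text{for }0\le h\le i .
\end{equation}

By \eqref{eq:b}, it is enough to prove that $\beta_i\le\rho_i^\alpha$ for all
$i\le I$ when $\eps$ is small; we then take $\ell=\ell_I$. If this is false, there
is a sequence of counterexamples $\Sigma_j$ with $\eps\to0$. For each of them, let
$i=i_j$ be the first index with $\beta_i>\rho_i^\alpha$. Since $\beta_i\to0$, we
have $i_j\to\infty$. Moreover \eqref{eq:ind} holds with
$N=\beta_i\rho_i^{-\alpha}$.

We dilate by $1/\rho_i$. Then $\Sigma_j\to\bC$ and $\ell_i\to0$. Let $f_j$ be the
gap from $\Sigma_j$ to $\sigma_{\ell_i}\Sigma_j$. By \eqref{eq:gap} and
\eqref{eq:a}, $f_j/\beta_i$ subconverges on $\reg\bC$ to a Jacobi field $f$ with
$|f|\le C(1+|X|)^{1+\alpha}$. It is odd, because $\sigma_{\ell_i}$ exchanges the
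two hypersurfaces. By Lemma~\ref{lem:kernel}, $f=-J_\ell$ for some $\ell$. Then
\eqref{eq:change} gives $b(\ell_i+\beta_i\ell,1)=o(\beta_i)$. This contradicts the
minimality of $\ell_i$.
\end{proof}

By rotating the first factor, Proposition~\ref{prop:decay} holds with $e_1$
replaced by any unit vector $e\in\R^{p+1}$. By exchanging $p$ and $q$ and
replacing $\Omega$ by its complement, it also holds for unit vectors
$e\in\R^{q+1}$. We choose the constants so that all these statements hold.

\subsection{Cones close to a cylinder}

\begin{prop}\label{prop:cones}
If a cone $K\in\cM$ is close enough to $\bC$, then a rotation of $K$ is invariant
by $G$.
\end{prop}

\begin{proof}
Fix a small $\eta>0$ and assume that $D\le\eps$; for a cone, $D$ does not depend
on the scale. We apply Proposition~\ref{prop:decay} for each $I$ and dilate by
$1/\rho_I$. This gives affine functions with $\|\ell\|_1\le\eta$ and
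$b(\ell,1)\le C_2\rho_I^\alpha$. A limit $\ell$ satisfies $b(\ell,1)=0$, so
$\sigma_\ell K=K$ by (c). Since $K$ is a cone, the linear hyperplane parallel to
$H_\ell$ is also a mirror of $K$.

So for each unit vector $e\in\R^{p+1}$, $K$ has a linear mirror with normal
$e+e'$, where $e'\perp\R^{p+1}$ and $|e'|\le\eta$. The reflection preserves
$\Omega$, because $\Omega$ is close to $\Omega_\bC$. Hence $e+e'$ is an
eigenvector of the symmetric matrix
$$
M(\Omega)=\int_\Omega X\otimes X\ e^{-|X|^2/2}\,dX .
$$
The matrix $M(\Omega_\bC)$ is scalar on each of the factors $\R^{p+1}$, $\R^k$ and
$\R^{q+1}$. The three eigenvalues are increasing in this order, because
conditioning a Gaussian vector on $q|x|^2<p|y|^2$ decreases the mean of $|x|^2$,
increases that of $|y|^2$ and does not affect $z$. So $M(\Omega)$ has two
orthogonal spectral subspaces $E_1$ and $E_2$ close to $\R^{p+1}$ and $\R^{q+1}$.

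The eigenvector $e+e'$ is close to $\R^{p+1}$, so it belongs to $E_1$. The
orthogonal projection $E_1\to\R^{p+1}$ is an isomorphism. So every direction of
$E_1$ is normal to a mirror, and $K$ is invariant by $O(E_1)$. The same argument
applies to $E_2$.
\end{proof}

\subsection{A tangent cylinder cannot rotate}

\begin{prop}\label{prop:norot}
Let $\Sigma$ be a minimal boundary. Assume that all its tangent cones at the
origin (resp.\ at infinity) are rotations of $\bC$ with multiplicity one, and that
$\bC$ is one of them. Then $\bC$ is the only one.
\end{prop}

\begin{proof}
The two cases are treated together, with scales tending to $0$ (resp.\ to
$\infty$). Let $R_j$ be a sequence of scales with $D(R_j)\to0$, and assume that
$D(\rho)$ does not tend to $0$. Take $\eta=\eps_1$, and let $\eps<\limsup D$ be
small enough for Proposition~\ref{prop:decay}. Let $R_j'$ be the largest scale
below $R_j$ such that $D(R_j')=\eps$. Then $R_j'/R_j\to0$, and $R_j'$ tends to $0$
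(resp.\ to $\infty$). So $\Sigma/R_j'$ subconverges to a rotation $K$ of $\bC$ for
which $D=\eps$.

We apply Proposition~\ref{prop:decay} to $\Sigma/R_j$, with
$I_j=\lfloor\log_2(R_j/R_j')\rfloor\to\infty$. We obtain affine functions
$\ell_j$, which subconverge to a linear function $\ell$. In the limit, the
cylinder $\bC$ satisfies $b(\ell,\rho_i)\le C_2\rho_i^{1+\alpha}$ for all $i$. By
homogeneity $b(\ell,1)=0$, and \eqref{eq:S2} gives $\ell=0$. So
$\nabla\ell_j\to0$.

We now look at the smallest scale. After the dilation by $1/\rho_{I_j}$, the
hypersurfaces converge to $K$, the mirrors subconverge to a hyperplane
$\{t=\lambda\}$, and the asymmetry $b$ at scale $1$ is at most
$C_2\rho_{I_j}^\alpha\to0$. By (c), $K$ is symmetric with respect to
$\{t=\lambda\}$, and hence to $\{t=0\}$. This holds for all the directions of
$\R^{p+1}$ and of $\R^{q+1}$. So $K$ is invariant by $G$.

The axis of $K$ is therefore an invariant subspace of dimension $k$. For small
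$\eps$ it is close to $\R^k$, so it equals $\R^k$. Thus $K=K'\times\R^k$, where the
link of $K'$ is a minimal orbit of $G$. This forces $K=\bC$, which contradicts
$D=\eps$.
\end{proof}

\section{Minimal cones invariant by $O(p+1)\times O(q+1)$}\label{sec:ode}

It remains to understand the invariant cones when $k=1$. We do not need to
classify them; the following alternative is enough.

\begin{prop}\label{prop:ode}
Let $k=1$ and let $K\in\cM$ be a cone invariant by $G$. Then either $K$ is smooth
outside the origin or $K=\bC$.
\end{prop}

\begin{proof}
Let $X=(x,y,z)\in K\setminus\{0\}$. A tangent cone at $X$ is invariant by the
translations along $X$ and along the tangent space of the orbit of $X$. If $x$ and
$y$ are non zero, these translations span a space of dimension $n-1$, so $X$ is
regular by (b). If $x=0$ and $y\ne0$, the tangent cone is $K'\times\R^{q+1}$, where
$K'\subset\R^{p+2}$ is invariant by $O(p+1)$. The regular part of the link of $K'$
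is a union of minimal parallels of $\S^{p+1}$, so it is the equator, and $X$ is
regular. The case $y=0$, $x\neq0$ is the same.

So we may assume that $K$ contains the pole $(0,0,1)$. On the unit sphere we use
the coordinates
$$
|x|=\sin s\cos\phi,\qquad|y|=\sin s\sin\phi,\qquad z=\cos s ,
$$
and we set $V(\phi)=\cos^p\phi\,\sin^q\phi$. This function has a single critical
point $\phi_0$ in $(0,\pi/2)$, which is its maximum, and $\bC=\{\phi=\phi_0\}$. A
tangent cone at the pole has the form $K'\times\R$, where the regular part of the
link of $K'$ is a union of minimal orbits of $G$. So it is $\bC$.

Hence, near the pole, the link of $K$ is generated by a single curve
$\phi=\phi(s)$. If $\theta$ is the angle between this curve and $\partial_s$, then
$\phi\to\phi_0$ and $\theta\to0$ as $s\to0$. The curve is a geodesic of the metric
$(V\sin^ds)^2(ds^2+\sin^2s\,d\phi^2)$. With the spherical arc length as parameter,
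this reads
$$
\dot s=\cos\theta,\qquad\dot\phi=\frac{\sin\theta}{\sin s},\qquad
\dot\theta=-(d+1)\cot s\,\sin\theta+\frac{V'(\phi)}{V(\phi)}\frac{\cos\theta}{\sin s}.
$$
So $E=V(\phi)\cos\theta$ satisfies
$$
\dot E=(d+1)V(\phi)\cot s\,\sin^2\theta\ge0 .
$$
But $E\le V(\phi_0)$, and $E\to V(\phi_0)$ as $s\to0$. Thus $E$ is constant and
$\phi=\phi_0$ near the pole. By (c), $K=\bC$.
\end{proof}

We can now prove the results of the introduction. A cone close to $\bC$ as a
varifold has density less than $\Lambda$, so it belongs to $\cM$. The first item
of Theorem~\ref{th:sym} therefore follows from Propositions~\ref{prop:cones} and
\ref{prop:ode}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mathcal T$ be the set of tangent cones at the given point, or at infinity.
They all have density $\Theta$, so $\mathcal T\subset\cM$. The set $\mathcal T$ is
compact and connected, since it is the limit set of a continuous precompact curve
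of dilations of $\Sigma$. By Theorem~\ref{th:simon}, no element of $\mathcal T$ is
smooth outside the origin, because $\bC\in\mathcal T$ is not. By the first item of
Theorem~\ref{th:sym}, the rotations of $\bC$ then form an open subset of
$\mathcal T$. This subset is also closed, so it is all of $\mathcal T$.
Proposition~\ref{prop:norot} concludes the proof.
\end{proof}

\begin{proof}[Proof of the second item of Theorem~\ref{th:sym}]
By Theorem~\ref{th:main} if $k=1$, and by Proposition~\ref{prop:norot} if
$k\ge2$, we have $D(\rho)\to0$ as $\rho\to\infty$. Take $\eta=\eps_1$. After a
dilation, we may assume that $D(\rho)\le\eps$ for all $\rho\ge1$.
Proposition~\ref{prop:decay}, applied to $2^{-I}\Sigma$, gives an affine function
with $\|\ell\|_1\le\eta$ and $b(\ell,1)\le C_22^{-I\alpha}$ for $\Sigma$. Letting
$I\to\infty$ and using (c), we obtain $\ell$ with $\sigma_\ell\Sigma=\Sigma$. The
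linear hyperplane parallel to $H_\ell$ is then a mirror of $\bC$, so
$\nabla\ell=0$ by \eqref{eq:S2}.

Hence, for each unit vector $e\in\R^{p+1}$, $\Sigma$ has a mirror
$\{\langle x,e\rangle=\lambda(e)\}$. We translate $\Sigma$ so that $\lambda$
vanishes on an orthonormal basis. Then $(x,y,z)\mapsto(-x,y,z)$ preserves
$\Sigma$, so $\{\langle x,e\rangle=-\lambda(e)\}$ is a mirror too. Thus $\Sigma$ is
invariant by the translation by $4\lambda(e)e$. Since $\bC$ is not invariant along
$e$, we get $\lambda(e)=0$. So $\Sigma$ is invariant by $O(p+1)$. The factor
$\R^{q+1}$ is treated in the same way.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Here $p=q=k=1$ and $\Theta=\pi/2$. By Theorems~\ref{th:simon} and \ref{th:main},
it is enough to show that, for small $\delta$, a cone of $\cM$ of density less
than $\frac\pi2+\delta$ is either smooth outside the origin or a rotation of
$\bC$. Otherwise, there are cones $K_j\to K$ which are not rotations of $\bC$,
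which have singular points $P_j\to P\in\S^4$, and whose densities have upper limit
at most $\pi/2$.

A tangent cone of $K_j$ at $P_j$ is $K'\times\R$. By (b), $K'$ is the cone over a
smooth embedded minimal surface of $\S^3$, which is not an equator. By \cite{Alm}
and \cite[Theorem B]{MaNe}, such a surface has area at least $2\pi^2$, with
equality only for a Clifford torus. So $K_j$, and then $K$, has density at least
$\pi/2$ at $P_j$, respectively $P$. As the density of $K$ at the origin is at most
$\pi/2$, $K$ splits along $P$. By the equality case, it is a rotation of $\bC$.
This contradicts the first item of Theorem~\ref{th:sym}.
\end{proof}

\appendix

\section{Positive Jacobi fields on a half cone}

This appendix contains the lemma used in the last step of the proof of
Lemma~\ref{lem:contact}.

\begin{lem}\label{lem:cone}
Let $K\in\cM$ be a non flat cone and let $f$ be a positive Jacobi field on
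$\reg K\cap\{t>0\}$. Then there are a compact set $W\subset\reg K\cap\{t>0\}$ and
numbers $\gamma<1$ and $c>0$ such that $\sup_{\rho W}f\ge c\rho^\gamma$ for all
$\rho\le1$.
\end{lem}

\begin{proof}
Let $S$ be the regular part of the link of $K$. On $S$ we have
$\Delta t=-(n-1)t$. By (b) and the area bounds, there are Lipschitz functions
$0\le\chi_i\le1$ with compact support in $S$ such that $\chi_i\to1$ almost
everywhere and $\int|\nabla\chi_i|^2\to0$. The function $\varphi=\chi_it_+$
satisfies
$$
\int_S|\nabla\varphi|^2=(n-1)\int_S\varphi^2+\int_St_+^2|\nabla\chi_i|^2 .
$$
By (c), $A$ does not vanish identically on $S\cap\{t>0\}$. So for large $i$,
$$
\int_S|\nabla\varphi|^2-|A|^2\varphi^2<(n-1)\int_S\varphi^2 .
$$
Hence there is a compact smooth domain $W\subset S\cap\{t>0\}$ on which the first
Dirichlet eigenvalue of $-\Delta-|A|^2$ is less than $n-1$. We choose
$\gamma\in(0,1)$ such that this eigenvalue is at most $\gamma(\gamma+n-2)$.

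Let $\varphi_1>0$ be the first eigenfunction and
$F(\rho)=\int_Wf(\rho\,\cdot)\,\varphi_1$. We multiply the Jacobi equation by
$\varphi_1$ and integrate by parts. Since $f>0$, the boundary term has a sign, and
we get
$$
F''+\frac{n-1}\rho F'\le\frac{\gamma(\gamma+n-2)}{\rho^2}F .
$$
So $h=\rho^{-\gamma}F$ is positive and $\rho^{n-1+2\gamma}h'$ is non increasing.
If $h'$ were positive at some point, $h$ would tend to $-\infty$ as $\rho\to0$.
Thus $h'\le0$, and $F(\rho)\ge F(1)\rho^\gamma$ for $\rho\le1$.
\end{proof}

\end{document}
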